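\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Memoir on the Periodic Trajectories of Algebraic Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{(Introduction)}

In 1980 V. Ivrii \cite{Iv} was led by his work on the eigenvalues of the Laplacian to the following question:

\medskip
{\em Do the periodic billiard trajectories in a bounded domain always form a set of measure zero?}
\medskip

He conjectured that in Euclidean space they do, and he showed that this gives the second term in Weyl's law. The conjecture is known for period three \cite{Ry,Vo} and, in the plane, for period four \cite{GK}. For all periods it is known in convex domains with analytic boundary, in domains with concave walls \cite{SV}, and in generic domains \cite{PS}. Period three in the hyperbolic plane is treated in \cite{BKNZ}.

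For boundaries made of algebraic pieces, the strongest results I know are the following two. Glutsyuk \cite{Gl} proved the conjecture for {\em odd} periods, in the plane, when the curves avoid the circular points at infinity. Weinreich \cite{We} proved it for all periods when the boundary is a {\em generic} plane curve. Neither result decides the case of a prescribed non-convex curve, and neither applies in higher dimensions.

I shall prove the conjecture, {\em for all periods}, for the following bounded, piecewise algebraic domains. The dimension $d\ge2$ is arbitrary and no convexity is assumed.

\begin{enumerate}
\item[I.] {\em Domains in $\R^d$ whose boundary lies in the zero set of a polynomial whose form of highest degree is not divisible by $x_1^2+\dots+x_d^2$.}
\item[II.] {\em Plane domains bounded by segments and circular arcs.}
\item[III.] {\em Plane domains whose boundary lies on a nonsingular projective curve, or on an irreducible curve of positive genus all of whose complex branches are smooth.}
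\item[IV.] {\em All piecewise algebraic domains in hyperbolic space of dimension $d$.}
\end{enumerate}

I do not settle the conjecture for arbitrary smooth boundaries, nor for those Euclidean algebraic tables which fall outside I--III.

The method shares its starting point, a closed chain of equations, with Bricard's study of the articulated octahedron \cite{Br}. There, adjacent dihedrals are tied by algebraic equations. If the chain of equations closes in infinitely many ways, different links are forced to degenerate at the same moment, and the constants in a relation between them can be read off from that degenerate position. Now an open set of periodic trajectories is also a deformable closed chain, and its perimeter is constant. I shall deform it, in the complex domain, until all its sides have length zero at once. Type III is treated differently, by way of a question which Bricard also asks: when does the equation of one link decompose?

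Three ingredients come from other authors. Glutsyuk \cite{Gl} observed that isotropy passes from one side of a plane orbit to the next, and drew from this the parity of the period. The plan of continuing a periodic family until its length vanishes underlies Vasiliev's theorem on convex analytic domains \cite{SV}. The use of places follows the proof of the bellows theorem in \cite{CSW}.

\section{(The equations of a reflected polygon)}

I write $\ip{x}{y}$ for the scalar product, extended bilinearly to vectors over any field containing $\R$.

A {\em wall} is a connected real analytic hypersurface $W\subset\R^d$ on which some nonzero polynomial vanishes. The complex polynomials vanishing on $W$, or on any open part of $W$, form a prime ideal of height one which is stable under conjugation. They are therefore the multiples of one real polynomial $P$, irreducible over $\C$. Let $\Gamma$ be the complex hypersurface $P=0$, and let $P^*$ be the form of highest degree in $P$. The wall will be called {\em circular} if $P^*$ is divisible by $\ip{x}{x}$. Since the form of highest degree of a product is the product of those of the factors, a domain of type I has no circular wall.

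A {\em table} is a bounded open set whose boundary consists of finitely many disjoint walls, together with a part contained in an algebraic set of dimension at most $d-2$. Every bounded semialgebraic open set is a table. By enlarging the exceptional part we may suppose that $\nabla P\ne0$ on each wall. As usual, only those trajectories are counted which avoid the exceptional part and meet the walls transversally; the others form a null set.

Consider a closed trajectory with vertices $p_j$ on walls $W_j$, the index being taken modulo $k$. Let $u_j$ be the unit vector and $\ell_j$ the length of the side leaving $p_j$. Then
\begin{equation}\label{side}
p_{j+1}=p_j+\ell_ju_j\,,\qquad P_{j+1}(p_j+\ell_ju_j)=0\,,
\end{equation}
\begin{equation}\label{refl}
u_{j}=u_{j-1}-2\,\frac{\ip{u_{j-1}}{n_j}}{\ip{n_j}{n_j}}\,n_j\,,\qquad n_j=\nabla P_j(p_j)\,.
\end{equation}
I shall call {\em reflected polygon} any real solution of these equations with $p_j\in W_j$, $\ip{u_j}{u_j}=1$ and $\ip{u_j}{n_j}\ne0$. The $\ell_j$ may have either sign. The {\em perimeter} is
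\[
L=\ell_0+\ell_1+\dots+\ell_{k-1}\,.
\]
For a true trajectory all the $\ell_j$ are positive.

\section{(Deformability in general)}\label{s:def}

Start from a reflected polygon and let $(p_0,u_0)$ vary in a small connected neighbourhood $D\subset W_0\times S^{d-1}$. By transversality and the implicit function theorem, equations (\ref{side}) and (\ref{refl}) determine a unique nearby polygonal line of $k$ sides, which depends analytically on $(p_0,u_0)$. The polygon is {\em deformable} if this line closes up, that is $(p_k,u_k)=(p_0,u_0)$, throughout $D$.

If the polygon is not deformable, the data for which the line closes form a proper analytic subset of $D$, which has measure zero. The periodic trajectories with $k$ vertices form a subset of $(\R^d)^k$, so countably many such neighbourhoods account for all of them. Hence:

\medskip
{\em If Ivrii's conjecture fails for a table, then its walls carry a deformable reflected polygon with all sides positive.}
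\medskip

Take any deformable polygon, and consider on $D$ the forms $\beta_j=\ip{u_j}{dp_j}$. Since $u_{j+1}-u_j$ is normal to $W_{j+1}$, we have $\beta_{j+1}=\ip{u_j}{dp_{j+1}}$. Differentiating (\ref{side}) and using $\ip{u_j}{du_j}=0$, we find
\begin{equation}\label{beta}
\beta_{j+1}-\beta_j=d\ell_j\,.
\end{equation}
Summation over $j$ gives the classical fact:

\medskip
{\em The perimeter of a deformable polygon is constant.}
\medskip

The analytic functions on $D$ form an integral domain. The $\ell_j$ and the coordinates of the $p_j$ and $u_j$ therefore generate a field $K$ over $\C$. By transversality the second equation (\ref{side}) is not an identity in $\ell_j$. It follows, step by step, that $K$ is a finite extension of $\C(p_0,u_0)$.

\section{(Isotropic elements)}\label{s:iso}

Let $\F$ be an algebraically closed field of infinite transcendence degree over $\C$. All transcendence degrees are taken over $\C$ unless otherwise stated. An {\em isotropic element} of $\Gamma$ is a pair $(x,\eta)$ of vectors of $\F^d$ such that
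\[
P(x)=0\,,\qquad \eta\ne0\,,\qquad\ip{\eta}{\eta}=0\,.
\]
Let $[\eta]$ denote the ratios of the coordinates of $\eta$. The field $\C(x)$ has transcendence degree at most $d-1$, and $\C([\eta])$ at most $d-2$. The element is {\em general} if $\C(x,[\eta])$ has transcendence degree $2d-3$. Both bounds are then attained, and in particular $x$ is a generic point of $\Gamma$.

General elements evidently exist. They have three properties.

\medskip
(a) {\em Reflection takes a general element of $\Gamma$ to a general element of $\Gamma$.}
\medskip

The polynomial $\ip{\nabla P}{\nabla P}$ is positive on $W$, so it does not vanish at the generic point $x$. Formula (\ref{refl}) thus defines an orthogonal involution with coefficients in $\C(x)$. It sends $\eta$ to a nonzero isotropic vector $\eta'$, and $\C(x,[\eta'])=\C(x,[\eta])$.

\medskip
(b) {\em If $(x,\eta)$ is general, and $H$ is a real form not divisible by $\ip{x}{x}$, then $H(\eta)\neq0$.}
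\medskip

For $d\ge3$ the projective quadric $\ip{\eta}{\eta}=0$ is irreducible, and $[\eta]$ is a generic point of it. For $d=2$ the vector $\eta$ is proportional to $(1,\pm i)$, and a real binary form vanishing there is divisible by $x_1^2+x_2^2$.

\medskip
(c) {\em Let $(x,\eta)$ be a general element of a non-circular $\Gamma$. If $x'=x+s\eta$ lies on the hypersurface $\Gamma'$ of any wall, then $(x',\eta)$ is a general element of $\Gamma'$.}
\medskip

Scale $\eta$ so that one of its coordinates is $1$. The equation $P(x'-s\eta)=0$ in $s$ has its coefficients in $\C(x',[\eta])$, and its leading coefficient $\pm P^*(\eta)$ is not zero, by (b). Hence $x$ is algebraic over $\C(x',[\eta])$, and this field has transcendence degree $2d-3$.

\section{(Type I: walls which are not circular)}\label{s:I}

I shall use the theorem on the extension of places \cite[Ch.~VII, \S3]{La}. It states that a homomorphism from a subring of a field $K$ into an algebraically closed field $\F$ extends to a valuation ring $\mathcal O$ of $K$, with the maximal ideal of $\mathcal O$ as kernel. The elements of $\mathcal O$ will be called {\em finite}, and their images will be marked by a bar. Elements with nonzero image are units, and $\mathcal O$ is integrally closed. So if a polynomial has finite coefficients, and its leading coefficient has nonzero image, then its roots in $K$ are finite.

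Let a deformable polygon be given, none of whose walls is circular. Choose a general element $(x,\eta)$ of $\Gamma_0$, scaled so that one coordinate of $\eta$ is $1$. Let $\rho\in K$ be the reciprocal of the same coordinate of $u_0$, and put
\[
\xi_j=\rho u_j\,,\qquad s_j=\ell_j/\rho\,.
\]
The pairs $(p_0,[u_0])$ coming from $D$ are Zariski dense in $\Gamma_0\times\mathbb P^{d-1}$. Every polynomial relation satisfied by $(p_0,\xi_0)$ is therefore satisfied by $(x,\eta)$. We obtain a homomorphism of $\C$-algebras
\[
\C[p_0,\xi_0]\to\F\,,\qquad p_0\mapsto x\,,\quad\xi_0\mapsto\eta\,,
\]
which we extend to a place of $K$. From $\rho^2=\ip{\xi_0}{\xi_0}$ it follows that $\rho$ is finite and
\[
\bar\rho=0\,.
\]

Suppose that, for some $j$, the vectors $p_j$ and $\xi_j$ are finite and $(\bar p_j,\bar\xi_j)$ is a general element of $\Gamma_j$. This is so for $j=0$. The quantity $s_j$ is a root of
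\begin{equation}\label{root}
P_{j+1}(p_j+s\,\xi_j)=0\,.
\end{equation}
This equation has finite coefficients, and its leading coefficient $P_{j+1}^*(\xi_j)$ has nonzero image, by (b). Therefore $s_j$ is finite, and so is $p_{j+1}=p_j+s_j\xi_j$. By (c), the pair $(\bar p_{j+1},\bar\xi_j)$ is a general element of $\Gamma_{j+1}$.

Equation (\ref{refl}) is linear in the directions, so it holds for the $\xi$ as well as for the $u$. Its denominator has nonzero image at $\bar p_{j+1}$, as was seen in (a). Hence $\xi_{j+1}$ is finite and $(\bar p_{j+1},\bar\xi_{j+1})$ is again a general element.

The degeneration thus travels round the whole polygon, and all the $s_j$ are finite. But $L$ is a constant, and is consequently equal to its own image:
\[
L=\bar L=\bar\rho\,(\bar s_0+\bar s_1+\dots+\bar s_{k-1})=0\,.
\]

{\em A deformable reflected polygon whose walls are not circular has perimeter zero.}

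\medskip
Its sides cannot then all be positive. By Section \ref{s:def}:

\medskip
{\em Ivrii's conjecture holds for every table of type I.}

\section{(Type II: segments and circular arcs)}\label{s:II}

For a circle the leading coefficient of (\ref{root}) has image zero, and a vertex may escape to infinity. When all the walls are lines or circles, one can follow it there by means of series.

Let $d=2$, and let a deformable polygon on such walls be given. Write $u_j=(\cos\theta_j,\sin\theta_j)$ and $U_j=e^{i\theta_j}\in K$. Put $t=1/U_0$, and let $y$ be a coordinate of $p_0$ which is not constant on $W_0$. The field $K$ is algebraic over $\C(y,t)$. It can therefore be embedded in the field of Puiseux series in $t$ with coefficients in the algebraic closure $\F_0$ of $\C(y)$. Derivations extend uniquely to algebraic extensions, so the partial derivatives $\partial_y$, $\partial_t$ may be computed term by term.

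Call a series {\em even} if it lies in $\F_0((t^2))$, and {\em odd} if it lies in $t\,\F_0((t^2))$. The coordinates of $p_0$ lie in $\F_0$ and are even. Those of $u_0$ are odd.

We need one estimate. Fix any point $c$ of the plane, and put $q_j=\det(p_j-c,\,u_j)$. Then
\[
\beta_j=d\ip{p_j-c}{u_j}+q_j\,d\theta_j\,,
\]
so by (\ref{beta}) the form $dq_j\wedge d\theta_j$ is the same for all $j$. Hence so is
\[
J=\partial_yq_j\,\frac{\partial_tU_j}{U_j}-\partial_tq_j\,\frac{\partial_yU_j}{U_j}\,.
\]
To compute $J$, let $p_0-c=(a_1,a_2)$, $z=a_1+ia_2$ and $w=a_1-ia_2$. Then
\[
q_0=\frac{w\,t^{-1}-z\,t}{2i}\,,\qquad
J=-\frac{t^{-2}\,\partial_yw-\partial_yz}{2i}\,.
\]
Since $w$ is not constant on a real wall, $J$ has order $-2$ in $t$. On the other hand $\partial_y$ does not lower the order of a series, and $\partial_t$ lowers it by at most one. Thus $\ord J\ge\ord q_j-1$, that is,
\begin{equation}\label{polar}
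\ord q_j\le-1\qquad\mbox{for all $j$ and all $c$.}
\end{equation}

Suppose now that $p_j$ is even and $u_j$ is odd. If the next wall lies on a line $\ip{n}{x}=h$, then
\[
\ell_j=\frac{h-\ip{n}{p_j}}{\ip{n}{u_j}}
\]
is odd. If it lies on a circle of centre $c$ and radius $R$, then
\[
\ell_j=-\ip{p_j-c}{u_j}\pm i\,q_j\sqrt{1-R^2/q_j^2}\,.
\]
Here $q_j$ is odd. By (\ref{polar}) the series $R^2/q_j^2$ is even and of positive order, so the binomial expansion shows that the radical is even. Again $\ell_j$ is odd.

In both cases $p_{j+1}$ is even by (\ref{side}), and $u_{j+1}$ is odd by (\ref{refl}). By induction all the sides are odd series. Their sum $L$ is both odd and constant, so $L=0$.

\medskip
{\em Ivrii's conjecture holds for every table of type II.}

\section{(The equation of three vertices does not decompose)}\label{s:dec}

I turn to plane tables whose walls all lie on one irreducible curve, which may be circular. Let $C$ be the normalization of the complex projective curve. I assume that $C$ has genus $g\ge1$ and that every branch is smooth, that is, that the map $C\to\mathbb P^2$ is an immersion. Let the degree of the curve be $r+1$, so that $r\ge2$.

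The functions $z=x_1+ix_2$ and $w=x_1-ix_2$ are meromorphic and non-constant on $C$. Put
\[
\sigma(p,a)=\frac{z(p)-z(a)}{w(p)-w(a)}\,,\qquad\tau(p)=\frac{dz}{dw}(p)\,.
\]
At real points these are the values of $e^{2i\theta}$ for the chord and for the tangent. Three consecutive vertices $a,p,b$ of a trajectory therefore satisfy
\begin{equation}\label{three}
\sigma(p,a)\,\sigma(p,b)=\tau(p)^2\,.
\end{equation}
For generic $(a,p)$ this gives $r$ values of $b$. Let us examine whether they can fail to be conjugate over $\C(a,p)$.

Let $s=\sigma(p,a)$ and $E=\C(p,s)$. Each of the two lines through $p$ with slopes $s$ and $\tau(p)^2/s$ meets the curve in $r$ further points. Let $G$ be the Galois group over $E$ of the field generated by these $2r$ points. The monodromy group of a generic line section of an irreducible plane curve is the full symmetric group \cite[Ch.~III, \S1]{ACGH}. Hence $G$ acts as $S_r$ on each of the two sets of $r$ points.

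The two permutation characters are $1+\chi$ and $1+\chi'$, with $\chi$ and $\chi'$ irreducible. Their scalar product is the number of orbits of $G$ on the pairs $(a,b)$. So there is a single orbit unless $\chi=\chi'$.

Suppose that $\chi=\chi'$. The two actions then have the same kernel, and they differ by an automorphism of $S_r$. This automorphism preserves the number of fixed points. It therefore preserves transpositions, and is inner. Consequently one of the points $b$ satisfies $E(b)=E(a)$, and
\[
(p,a)\mapsto(p,b)
\]
is a birational transformation of $C\times C$. A rational map from a smooth surface to a curve of positive genus is a morphism, so this transformation is an automorphism. It preserves each curve $\{e\}\times C$, and the order of a function along that curve. Equation (\ref{three}) then requires
\begin{equation}\label{orders}
\ord_{\{e\}\times C}\,\sigma=\ord_e\tau\qquad\mbox{for every } e\in C\,.
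\end{equation}

Now $dz$ has poles, and its divisor has degree $2g-2\ge0$. It therefore has a zero $e$, at which $z$ is finite. Two cases arise.
\begin{enumerate}
\item The function $w$ is finite at $e$. Since the branch is smooth, $dw\ne0$ there. Thus $\tau$ has positive order, while $\sigma$ has order $0$.
\item The function $w$ has a pole of order $\nu$ at $e$. Then $\sigma$ has order $\nu$, while $\tau$ has order at least $\nu+2$.
\end{enumerate}
Both contradict (\ref{orders}). Hence $G$ is transitive on the pairs, and we may state:

\medskip
{\em The solutions of (\ref{three}) with $(a,p)$ generic are the generic points of a single irreducible surface $Y\subset C^3$. This surface has degree $r$ over $(a,p)$ and degree $r$ over $(p,b)$.}

\section{(The number of points of reflection)}\label{s:count}

We also need the degree $\alpha$ of $Y$ over $(a,b)$. Let $a$ and $b$ be independent generic points of $C$. Write $\sigma_a=\sigma(\cdot\,,a)$, and consider on $C$ the function
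\begin{equation}\label{Ra}
R_a=\frac{\tau}{\sigma_a}
=\frac{d\log(z-z(a))}{d\log(w-w(a))}
=1+\frac{d\log\sigma_a}{d\log(w-w(a))}\,.
\end{equation}
Equation (\ref{three}) reads $R_a(p)R_b(p)=1$.

Call a point of $C$ {\em constant} if it is defined over $\C$. A point which is a zero or pole of both $R_a$ and $R_b$ is constant, and there the two functions have the same order. No cancellation occurs in the product, so the equation has $2\deg R_a$ roots $p$, counted with multiplicity. They are of two kinds.

{\em Non-constant roots.} Such a root cannot be algebraic over $\C(a)$, for then $R_b(p)$ would be transcendental over $\C(a,p)$ and could not equal $1/R_a(p)$. So $(a,p)$ is generic, and $(a,p,b)$ is a generic point of $Y$. The function $R_a(p)R_b(p)-1$ vanishes simply along $Y$, because its derivative in $b$ is not zero. In characteristic zero the projection of $Y$ to $(a,b)$ is unramified at such a point. The root is therefore simple. These roots number $\alpha$.

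{\em Constant roots.} At a finite constant point $e$, the value $R_a(e)$ is $0$, or $\infty$, or a non-constant function of $a$. The value $R_b(e)$ is the same function of $b$, so $e$ is not a root. At a point $e$ at infinity, (\ref{Ra}) shows that $R_a(e)=R_b(e)$ is the ratio of the pole orders of $z$ and $w$. So $e$ is a root exactly when these orders are equal. Let $M$ be the number of such points.

At each of them $\sigma_a$ is finite and nonzero. It is also unramified, since the branch is smooth and $a$ does not lie on its tangent. The form $d\log(w-w(a))$ has a simple pole there. In a local parameter $t$ we thus have $R_a=1+h(a)t+\cdots$ with $h(a)\ne0$. As $a$ and $b$ are independent, $h(a)+h(b)\ne0$, and the root is simple. Altogether
\[
\alpha=2\deg R_a-M\,.
\]

To bound $\deg R_a$ from below, we count zeros of $R_a-1$. The $M$ points just considered are among them. Further, $\sigma_a$ is the projection from $a$ and has degree $r$. By Hurwitz's formula it has $2r+2g-2\ge2r$ points of ramification, counted with multiplicity.

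None of these points is constant, because the branches are smooth and $a$ is generic. None is $a$ itself, because $a$ is not a flex. At each of them the chord from $a$ is the tangent, and is not isotropic. Hence $\sigma_a$ is finite and nonzero there, and $d\log(w-w(a))$ is regular and nonzero. By (\ref{Ra}) these points are zeros of $R_a-1$, with the same multiplicities. Thus $\deg R_a\ge M+2r$, and
\begin{equation}\label{four}
\alpha\ge4r\,.
\end{equation}

{\em The middle vertex has at least four times as many determinations, given the two outer ones, as an outer vertex has, given the other two.}

\section{(Type III: a curve of positive genus)}

Suppose that the curve carries a deformable polygon with positive sides. Any two consecutive vertices then serve as local coordinates on $D$, and so are algebraically independent.

Let $X$ be a smooth projective surface with function field $\C(p_0,\dots,p_{k-1})$. Each vertex defines a morphism $p_j\colon X\to C$. Let $f_j$ be the numerical class of its fibre. Then $f_j^2=0$, and $f_j\cdot f_l$ is the degree of the map $(p_j,p_l)\colon X\to C\times C$, taken to be zero if this map is not dominant.

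By Section \ref{s:dec}, three consecutive vertices map $X$ onto $Y$. It follows that $f_{j-1}\cdot f_j=f_j\cdot f_{j+1}$, so these numbers have a common value $N>0$. By (\ref{four}),
\begin{equation}\label{wide}
f_{j-1}\cdot f_{j+1}=\frac{\alpha}{r}\,N\ge4N\,.
\end{equation}

By the Hodge index theorem \cite[V.1.9]{Ha}, the intersection form on numerical classes is nondegenerate with exactly one positive square. (Reading the growth of degrees from this Lorentzian geometry is a familiar device in the dynamics of surfaces; see \cite{Ca}.) The form is therefore negative semidefinite on $f_j^\perp$, and $\|v\|=\sqrt{-v^2}$ satisfies the triangle inequality there.

For a class $f$ with $f^2=0$ and $f\cdot f_j>0$, put $\hat f=f/(f\cdot f_j)$. The difference of two such normalized classes lies in $f_j^\perp$, and
\[
\|\hat f-\hat f'\|^2=\frac{2\,f\cdot f'}{(f\cdot f_j)(f'\cdot f_j)}\,.
\]
Let $\lambda_j=\sqrt{f_0\cdot f_j}$, and suppose $\lambda_j>0$. With (\ref{wide}) we get
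\[
\sqrt{\frac8N}\le\|\hat f_{j-1}-\hat f_{j+1}\|
\le\|\hat f_{j-1}-\hat f_0\|+\|\hat f_0-\hat f_{j+1}\|
=\sqrt{\frac2N}\;\frac{\lambda_{j-1}+\lambda_{j+1}}{\lambda_j}\,,
\]
that is,
\[
\lambda_{j+1}-\lambda_j\ge\lambda_j-\lambda_{j-1}\,.
\]
Since $\lambda_0=0$ and $\lambda_1=\sqrt N$, induction gives $\lambda_j\ge j\sqrt N$ for all $j$. But the polygon closes, so $f_k=f_0$ and $\lambda_k=0$. This is a contradiction.

A nonsingular curve of degree at least three satisfies the hypotheses of Section \ref{s:dec}. A nonsingular curve of lower degree which bounds a table is an ellipse or a circle, and falls under type I or II. Hence:

\medskip
{\em Ivrii's conjecture holds for every table of type III, and in particular for every table bounded by a nonsingular plane algebraic curve.}

\section{(Type IV: hyperbolic space; the sphere)}

In curved space the exception of circular walls disappears. Let the space be given by $\ip{x}{x}=\kappa$ in $\R^{d+1}$. For the sphere, $\kappa=1$ and the form is positive definite. For hyperbolic space, $\kappa=-1$, the form has signature $(d,1)$, and one sheet is taken.

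A wall is now a connected analytic hypersurface of this quadric on which a nonzero homogeneous polynomial vanishes. This means that it is algebraic in the Klein model, or equivalently in the Poincar\'e model. As before, we may take this polynomial $P$ to be real and irreducible over $\C$. It is then not divisible by $\ip{x}{x}$, which does not vanish on the wall. Let $\Gamma$ be the Zariski closure of the wall in the complex quadric; it is irreducible of dimension $d-1$.

Let $(c_j,s_j)$ now stand for $(\cos\ell_j,\sin\ell_j)$ or $(\cosh\ell_j,\sinh\ell_j)$, so that $c_j^2+\kappa s_j^2=1$. The side leaving $p_j$ in the unit direction $u_j\perp p_j$ arrives at
\[
p_{j+1}=c_jp_j+s_ju_j\qquad\mbox{in the direction}\qquad u_j'=-\kappa s_jp_j+c_ju_j\,.
\]
The vector $u_{j+1}$ is obtained from $u_j'$ by (\ref{refl}), the gradient being taken with respect to the form. By Euler's identity this gradient is tangent to the quadric.

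Section \ref{s:def} applies as it stands, since (\ref{beta}) is the formula for the first variation of length. For $K$ we take the field generated by the $c_j$, the $s_j$ and the coordinates of the $p_j$ and $u_j$.

An isotropic element is now a pair $(x,\eta)$ with $x\in\Gamma$, $\eta\ne0$ and $\ip{x}{\eta}=\ip{\eta}{\eta}=0$. It is general if $\C(x,[\eta])$ has the greatest possible transcendence degree, which is again $2d-3$. Property (a) holds with the same proof. Property (b) takes a stronger form:

\medskip
(b$'$) {\em If $(x,\eta)$ is general, then $P'(\eta)\ne0$ for the polynomial $P'$ of every wall.}
\medskip

Suppose that $\C([\eta])$ had transcendence degree at most $d-2$. Then $x$ would have transcendence degree $d-1$ over $\C([\eta])$, and would be a generic point of $\Gamma$ over that field. The linear equation $\ip{x}{\eta}=0$ would hold on all of $\Gamma$. So $\eta$ would be orthogonal to a real point of the wall and to the tangent space of the wall at that point. It would then be proportional to the real normal, which is not isotropic. Hence $[\eta]$ has transcendence degree $d-1$. It is a generic point of the irreducible quadric $\ip{\eta}{\eta}=0$ in $\mathbb P^d$, and (b$'$) follows.

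Property (c) now holds for every wall, with $x'=\pm(x+s\eta)$. The proof is the same, the leading coefficient being $\pm P(\eta)$.

Choose $\rho$, the vectors $\xi_j=\rho u_j$ and the place as in Section \ref{s:I}. This is legitimate because the pairs $(p_0,[u_0])$ are Zariski dense in the irreducible bundle over $\Gamma_0$ with fibres $\mathbb P(x^\perp)$. Again $\bar\rho=0$.

Suppose that $p_j$ and $\xi_j$ are finite and have a general element as image. Then $c_j\ne0$ in $K$, for otherwise $P_{j+1}(\xi_j)=0$, contrary to (b$'$). The quantity $t_j=s_j/(c_j\rho)$ satisfies
\[
P_{j+1}(p_j+t_j\xi_j)=0\,,\qquad c_j^2\,(1+\kappa\rho^2t_j^2)=1\,.
\]
The leading coefficient $P_{j+1}(\xi_j)$ of the first equation has nonzero image, so $t_j$ is finite. The second equation then shows that $c_j$ is finite, and
\[
\bar c_j=\pm1\,,\qquad\bar s_j=0\,.
\]
The vectors $p_{j+1}$ and $\rho u_j'$ are therefore finite, with images $\bar c_j(\bar p_j+\bar t_j\bar\xi_j)$ and $\bar c_j\bar\xi_j$. Properties (c) and (a) carry the hypothesis to the index $j+1$.

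Consequently the product
\[
\prod_{j=0}^{k-1}\left(c_j+\sqrt{-\kappa}\;s_j\right)
\]
has image $\pm1$. But this product is the constant $e^{L}$ in hyperbolic space, and the constant $e^{iL}$ on the sphere. In the first case $L=0$.

\medskip
{\em Ivrii's conjecture holds for every piecewise algebraic table in hyperbolic space. On the sphere, an open set of periodic trajectories between algebraic walls can exist only if their length is an integer multiple of $\pi$.}
\medskip

The spherical exception does occur. In the octant, almost every trajectory closes after three reflections and has length $\pi$ (compare \cite{BKNZ}).

\section{(Discussion)}

For tables of the four types, then, the periodic trajectories of all periods form a null set. I shall point out three consequences.

$1^\circ$ {\em Weyl's law.} Ivrii's theorem \cite{Iv} concerns a compact Riemannian manifold $\Omega$ with smooth boundary whose periodic billiard trajectories form a null set. It states that the number of eigenvalues of the Laplacian below $\lambda^2$ is
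\[
\frac{\omega_d\,|\Omega|}{(2\pi)^d}\,\lambda^d\mp
\frac{\omega_{d-1}\,|\partial\Omega|}{4\,(2\pi)^{d-1}}\,\lambda^{d-1}+o(\lambda^{d-1})\,.
\]
Here $\omega_d$ is the volume of the unit ball of $\R^d$, and the upper and lower signs belong to the Dirichlet and Neumann problems. {\em This formula therefore holds for every table of types I--IV with smooth boundary.}

$2^\circ$ {\em Affine images.} To apply an affine map to a table is the same as to change the quadratic form $\ip{x}{x}$. Up to a factor, only finitely many quadratic forms divide the forms $P^*$ of the walls. Hence {\em among the affine images of any piecewise algebraic table in $\R^d$, all but finitely many, up to similarity, satisfy Ivrii's conjecture.}

$3^\circ$ {\em Invisibility.} Plakhov \cite{Pl} has conjectured that a system of mirrors cannot be invisible along a set of reflected rays of positive measure. Invisibility means that a ray of direction $u_0$, after reflections at $p_1,\dots,p_k$, leaves along the same oriented line. Close the path by a side from $p_k$ to $p_1$, of direction $u_0$ and of signed length $-\ip{p_k-p_1}{u_0}$. A set of such rays of positive measure would give, as in Section \ref{s:def}, a deformable polygon of perimeter
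\[
L=\sum_{j=1}^{k-1}\ell_j\left(1-\ip{u_j}{u_0}\right)>0\,.
\]
By Section \ref{s:I}, {\em Plakhov's conjecture holds in every dimension for non-circular algebraic mirrors.} The plane case with an odd number of reflections is in \cite{Gl}.

What remains open among algebraic tables is Euclidean and involves circular walls. An example is a table bounded by arcs of both circles and ellipses. There a vertex can escape to infinity, as in Section \ref{s:II}, and the series may then acquire radicals which destroy their parity. I have not been able to exclude this.

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris, {\em Geometry of Algebraic Curves, Vol.~I}, Springer, 1985.

\bibitem{BKNZ} V. Blumen, K. Y. Kim, J. Nance and V. Zharnitsky, Three-period orbits in billiards on the surfaces of constant curvature, {\em Int. Math. Res. Not.} (2012), 5014--5024.

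\bibitem{Br} R. Bricard, M\'emoire sur la th\'eorie de l'octa\`edre articul\'e, {\em J. Math. Pures Appl.} (5) 3 (1897), 113--148. English translation by E. A. Coutsias, arXiv:1203.1286.

\bibitem{Ca} S. Cantat, Sur les groupes de transformations birationnelles des surfaces, {\em Ann. of Math.} 174 (2011), 299--340.

\bibitem{CSW} R. Connelly, I. Sabitov and A. Walz, The bellows conjecture, {\em Beitr\"age Algebra Geom.} 38 (1997), 1--10.

\bibitem{Gl} A. Glutsyuk, On odd-periodic orbits in complex planar billiards, {\em J. Dyn. Control Syst.} 20 (2014), 293--306.

\bibitem{GK} A. Glutsyuk and Yu. Kudryashov, No planar billiard possesses an open set of quadrilateral trajectories, {\em J. Mod. Dyn.} 6 (2012), 287--326.

\bibitem{Ha} R. Hartshorne, {\em Algebraic Geometry}, Springer, 1977.

\bibitem{Iv} V. Ya. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, {\em Funct. Anal. Appl.} 14 (1980), 98--106.

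\bibitem{La} S. Lang, {\em Algebra}, revised third edition, Springer, 2002.

\bibitem{PS} V. Petkov and L. Stojanov, On the number of periodic reflecting rays in generic domains, {\em Ergodic Theory Dynam. Systems} 8 (1988), 81--91.

\bibitem{Pl} A. Plakhov, {\em Exterior Billiards}, Springer, 2012.

\bibitem{Ry} M. Rychlik, Periodic points of the billiard ball map in a convex domain, {\em J. Differential Geom.} 30 (1989), 191--205.

\bibitem{SV} Yu. Safarov and D. Vassiliev, {\em The Asymptotic Distribution of Eigenvalues of Partial Differential Operators}, Amer. Math. Soc., 1997.

\bibitem{Vo} Ya. B. Vorobets, On the measure of the set of periodic points of a billiard, {\em Math. Notes} 55 (1994), 455--460.

\bibitem{We} M. Weinreich, Algebraic billiards in the Fermat hyperbola, arXiv preprint, 2024.

\end{thebibliography}

\end{document}
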